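\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\lqed}{\hfill$\triangle$\medskip}
\newcommand{\step}[1]{\bigskip\noindent{\bf STEP #1.}\ }
\newcommand{\reals}{{\mathbb R}}
\newcommand{\integers}{{\mathbb Z}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\id}{{\rm id}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\calu}{{\cal U}}
\newcommand{\calt}{{\cal T}}

\title{{\bf Almost Actions of Compact Groups\\ Are Close to Actions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A map from a compact group to a matrix group which nearly respects products can be corrected, by averaging, to one which respects them exactly. Grove, Karcher, and Ruh \cite{gkr} proved this for compact Lie targets, and de la Harpe and Karoubi \cite{hk} for groups of operators. Kazhdan \cite{kaz} extended the unitary case to amenable groups, and Chirvasitu \cite{ch} has treated Banach--Lie targets. These are answers to Ulam's stability question \cite{ul} for targets which have a logarithm near the identity and a smooth multiplication on a Banach manifold. Groups of diffeomorphisms have neither.

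Weinstein took up this nonlinear case in \cite{we1}, where he showed that an almost invariant submanifold lies near an invariant one. (Karcher and Zambon \cite{za} later made his estimate linear.) That theorem applies to almost actions of finite groups. Its stated goal was an almost-homomorphism theorem for maps from a compact group to the smooth bisections of a Lie groupoid. In \S5 of \cite{we2} he singled out a special case, which we paraphrase.

\medskip\noindent{\bf Almost Action Conjecture.} {\em Let $\sigma$ map a compact group $G$ to the diffeomorphisms of a compact riemannian manifold $M$. If the $C^1$ distance from $\sigma_g\sigma_h$ to $\sigma_{gh}$ is small for all $g$ and $h$, then $\sigma$ is close to a homomorphism. How small the distance must be depends on bounds for the first two derivatives of the $\sigma_g$, for the curvature of $M$, and for the reciprocal of its injectivity radius.}

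\medskip
The group, the dimension, and the derivatives of the curvature do not appear in this list, so the conjecture cannot be reached by a compactness argument. The application which Weinstein had in view, the linearization of proper groupoids, was obtained by Zung \cite{zu}, who avoided bisections and averaged maps from the groupoid to the group instead (see also \cite{cs}). As far as we know, both the conjecture and the problem for bisections have remained open.

In this paper we solve both problems. The conjecture holds with linear estimates, and with constants depending only on the listed bounds. The map $\sigma$ need only be measurable. It may be completely arbitrary when $G$ is a compact Lie group, or when $G$ is an amenable group. We also show that second derivatives are not needed: it is enough that the first derivative vary little over distances comparable to the defect. This last condition cannot be dropped, and neither can the bounds on the first derivative and the injectivity radius.

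Like Weinstein, we identify an action with its set of orbit maps, a submanifold of the space of maps $G\to M$ which is invariant under right translations. The usual averaging scheme replaces $\sigma$ by an average and starts again. At each stage it needs second derivatives of the previous average, and a curvature bound does not control these. Our scheme keeps $\sigma$ fixed. We use it to define a single operator on maps $G\to M$ which commutes with translations and is nearly a retraction onto the approximate orbits. Hadamard's graph transform (see \cite{hps}) finds the attractor of this operator. The attractor is unique, and therefore invariant. For bisections we cut out the invariant submanifold by an invariant equation instead. That argument carries over to a space of maps the two main devices of \cite{we1}, a zero set in the manner of Whitney and an averaged projection in the manner of \cite{hk}.

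Section 2 contains the definitions and the statements of the theorems. Section 3 collects the estimates from riemannian geometry. In Section 4 we outline the proof of the main theorem and then give the details. Section 5 treats bisections and is independent of Sections 3 and 4. Section 6 contains the counterexamples and some questions, and an Appendix deals with discontinuous maps.

We make no attempt to compute constants. Except in Section 5, the constant implied by $O(\cdot)$ depends only on the bound $L$ for first derivatives, and ``small'' means below a threshold depending only on $L$. Single bars denote lengths of vectors and supremum norms, and double bars denote operator norms.

\section{Bounded geometry and distance between maps}

All manifolds are without boundary. Adapting a term from \cite{we1}, we call a compact riemannian manifold $M$ {\bf gentle} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. Every compact riemannian manifold becomes gentle after rescaling, by a factor depending only on its curvature and injectivity bounds.

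\subsection{Almost actions}

We compare tangent vectors at points less than $1$ apart by parallel translation along the shortest geodesic, and we omit this translation from the notation. For $C^1$ maps $\phi,\phi':M\to M$ we put
$$d_0(\phi,\phi')=\sup_x d(\phi x,\phi'x),\qquad d_1(\phi,\phi')=\sup_x\|D\phi(x)-D\phi'(x)\|,$$
$$\osc_r\phi=\sup_{d(x,x')\le r}\|D\phi(x)-D\phi(x')\|,$$
whenever the points involved are close enough for these to make sense.

Let $L\ge1$ and $0<\epsilon\le\delta<1/L$. An {\bf $(L,\epsilon,\delta)$-almost action} of a group $G$ is a family of $C^1$ maps $\sigma_g:M\to M$, with $\sigma_e=\id$, such that for all $g$ and $h$:
\begin{itemize}
\item[(i)] $\|D\sigma_g\|\le L$;
\item[(ii)] $d_0(\sigma_g\sigma_h,\sigma_{gh})\le\epsilon$ and $d_1(\sigma_g\sigma_h,\sigma_{gh})\le\delta$;
\item[(iii)] $\osc_\epsilon\sigma_g\le\delta$.
\end{itemize}

Here is our main result.

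\begin{thm}\label{thm-main}
For each $L\ge1$ there are constants $\delta_0>0$ and $C$, depending on $L$ alone, with the following property. Let $\sigma$ be an $(L,\epsilon,\delta)$-almost action of $G$ on a gentle manifold $M$, with $\delta\le\delta_0$ and with image relatively compact in the $C^1$ topology. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $G$ is compact and $\sigma$ is Borel measurable;
\item[(b)] $G$ is a compact Lie group;
\item[(c)] $G$ is amenable as a discrete group.
\end{itemize}
Then there is a homomorphism $\psi$ from $G$ to the $C^\infty$ diffeomorphisms of $M$ such that
$$d_0(\psi_g,\sigma_g)\le C\epsilon\quad\mbox{and}\quad d_1(\psi_g,\sigma_g)\le C\delta$$
for all $g$. In case (a), $\psi$ is continuous.
\end{thm}

The relative compactness plays no part in the estimates. It is automatic when $G$ is compact and $\sigma$ is continuous, and also under the hypotheses of the conjecture.

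\begin{cor}[Almost Action Conjecture]\label{cor-aac}
For each $L\ge1$ there are constants $\epsilon_0>0$ and $C$ with the following property. Let $\sigma$ map $G$ to the $C^2$ diffeomorphisms of a gentle manifold, with $\|D\sigma_g\|\le L$ and $\|\nabla D\sigma_g\|\le L$, and suppose that (a), (b), or (c) holds. If $d_i(\sigma_g\sigma_h,\sigma_{gh})\le\epsilon\le\epsilon_0$ for $i=0,1$ and all $g,h$, then there is a homomorphism $\psi$ to the $C^\infty$ diffeomorphisms with $d_i(\psi_g,\sigma_g)\le C\epsilon$ for $i=0,1$ and all $g$.

If the hypothesis is made only for $i=0$, the conclusion holds with $C\sqrt\epsilon$ in place of $C\epsilon$ for $i=1$.
\end{cor}

\subsection{Bisections}

Let $\Gamma$ be a Hausdorff Lie groupoid over a compact manifold $M$, with source $s$ and target $t$. The product $ab$ is defined when $s(a)=t(b)$. A section $\beta$ of $s$ acts on arrows by $\beta\cdot a=\beta(t(a))\,a$, and sections are multiplied by the rule $(\beta\beta')(x)=\beta\cdot\beta'(x)$. The unit section is written $1$. The invertible sections, those for which $t\circ\beta$ is a diffeomorphism, are the {\bf bisections}. For the pair groupoid $M\times M$ they are the diffeomorphisms of $M$, and for the gauge groupoid of a principal bundle they are its automorphisms.

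Fix closed embeddings of $M$ and $\Gamma$ in euclidean spaces, and use them to define $d_0$, $d_1$, and $\osc_r$ for maps $M\to\Gamma$, extending derivatives by zero on the normal spaces of $M$. Conditions (i)--(iii) then make sense for sections.

\begin{thm}\label{thm-bis}
Given $L\ge 1$ and a compact set $Z\subset\Gamma$, there are constants $\delta_0>0$ and $C$ with the following property. Let $G$ be any compact group, and let $\sigma$ be a continuous map from $G$ to the $C^1$ sections of $s$ with values in $Z$. Suppose that $\sigma_e=1$ and that (i)--(iii) hold with $0<\epsilon\le\delta\le\delta_0$. Then there is a continuous homomorphism $\rho$ from $G$ to the $C^\infty$ bisections of $\Gamma$ with $d_0(\rho_g,\sigma_g)\le C\epsilon$ and $d_1(\rho_g,\sigma_g)\le C\delta$ for all $g$.
\end{thm}

Here the constants depend on the embedded groupoid, but not on $G$.

\begin{rmk}\label{rmk-palais}{\em
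A continuous homomorphism from a compact group to the $C^1$ bisections satisfies the hypotheses for every $\epsilon>0$, with $\delta\to0$ as $\epsilon\to0$. It is therefore a $C^1$ limit, uniformly in $g$, of homomorphisms to the $C^\infty$ bisections. For the pair groupoid and a Lie group this goes back to Palais \cite{pa}.}
\end{rmk}

\section{Geometry at the scale of the defect}

In this section $M$ is gentle. We write $\ell(p,q)=\exp_p^{-1}q$.

\subsection{Comparison estimates}

The facts in the next lemma are standard; see \cite{ka} and Sections 6 and 8 of \cite{bk}. We recall their proofs because it matters that the dimension does not enter.

\begin{lemma}\label{lem-geom}
There is a universal $r_0>0$ such that the following hold for $r\le r_0$, with universal constants.
\begin{itemize}
\item[(1)] Parallel translation around a loop of length $r$ differs from the identity by $O(r^2)$.
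\item[(2)] Balls of radius $r$ are convex. If $p_t$ and $q_t$ are curves with $d(p_t,q_t)\le r$, then $d(p_t,q_t)$ grows at rate at most $|\dot q-\dot p|$, and
$$\frac{\nabla}{dt}\ell(p_t,q_t)=\dot q-\dot p+O(r^2)(|\dot p|+|\dot q|).$$
\item[(3)] A family of points $q_k$ in a closed ball of radius $r$, parametrized by a probability space, has a center of mass $c$. It is the unique nearby solution of $\int\ell(c,q_k)\,dk=0$, and it lies in the same ball. Under a variation of the family,
$$\dot c=\int W_k\dot q_k\,dk,\qquad W_k=H^{-1}D_q\ell(c,q_k)=I+O(r^2),$$
where $H=-\int\nabla_p\ell(c,q_k)\,dk$.
\end{itemize}
\end{lemma}
\pf The operator norm of the curvature tensor is bounded by a universal multiple of the sectional curvature bound. For (1), span the loop by the cone of geodesics from its base point, which has area $O(r^2)$.

In (2), the first two claims follow from the lower bound $\frac12$ for the convexity radius and from the first variation formula. The derivative of $\ell$ is $J'(0)$, where $J$ is the Jacobi field on $[0,1]$ with end values $\dot p$ and $\dot q$. Since $|J''|=O(r^2)|J|$, the formula follows.

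By (2), the function $\frac12\int d(\cdot,q_k)^2dk$ is strictly convex near the ball, and its gradient does not point inward along the boundary. This gives the center of mass. Differentiating its equation gives the formula for $\dot c$. \qed

By (1), two ways of identifying tangent spaces through a bounded number of points at mutual distance $O(r)$ differ by $O(r^2)$. We will use this without comment.

\subsection{Oscillation of derivatives}

\begin{lemma}\label{lem-osc}
Let $\phi$ and $\phi'$ be $C^1$ maps $M\to M$ with derivatives $O(1)$. Let $r$ be small, and suppose that $\osc_r\phi$ and $\osc_r\phi'$ are at most $\omega$.
\begin{itemize}
\item[(1)] If $K=O(1)$, then $\osc_{Kr}\phi$ and $\osc_r(\phi\phi')$ are $O(\omega+r^2)$.
\item[(2)] If $d_0(\phi,\phi')\le\epsilon\le r$, then $d_1(\phi,\phi')=O(\epsilon/r+\omega+r^2)$.
\item[(3)] If $d_0(\phi,\id)<1$ and $d_1(\phi,\id)\le\frac12$, then $\phi$ is a diffeomorphism and $\|D\phi^{-1}\|\le2$.
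\end{itemize}
\end{lemma}
\pf For (1), cut a geodesic of length $Kr$ into pieces of length at most $r$, and then apply the chain rule.

For (2), let $\gamma$ be a unit speed geodesic of length $r$ starting at $x$ with velocity $\xi$, and put $p=\phi x$. The curves $\ell(p,\phi\gamma(t))$ and $\ell(p,\phi'\gamma(t))$ in $T_pM$ stay within $O(\epsilon)$ of each other. Their velocities are $D\phi(x)\xi$ and $D\phi'(x)\xi$, up to $O(\omega+r^2)$. Now integrate over $[0,r]$.

In (3), $\phi$ is a covering map homotopic to the identity, so it has one sheet. \qed

Given an $(L,\epsilon,\delta)$-almost action with $\delta$ small, we write $\phi\approx\phi'$ to mean that $d_0(\phi,\phi')=O(\epsilon)$ and $d_1(\phi,\phi')=O(\delta)$. By (iii) and Lemma \ref{lem-osc}(1), each $D\sigma_g$ varies by $O(\delta)$ over distances $O(\epsilon)$. Hence, for maps with derivatives $O(1)$,
\begin{equation}\label{eq-rules}
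\phi\approx\phi'\quad\Longrightarrow\quad\sigma_g\phi\approx\sigma_g\phi'\quad\mbox{and}\quad\phi\chi\approx\phi'\chi .
\end{equation}
It follows that any family $\sigma'_g\approx\sigma_g$ with $\sigma'_e=\id$ is an $(L+1,O(\epsilon),O(\delta))$-almost action.

\section{The main theorem}

In this section we prove Theorem \ref{thm-main}. Call a family of maps $\tau_g$ {\bf regular} if the point $\tau_g(x)$ and the derivative $D\tau_g(x)$ are uniformly continuous functions of $(g,x)$. We work under the following hypothesis.

\begin{itemize}
\item[(U)] The topological group $G$ has a basis of conjugation-invariant neighborhoods of $e$. There is a right-invariant mean $\int\cdot\,dk$ on its bounded uniformly continuous functions. The family $\sigma$ is regular.
\end{itemize}

This holds if $G$ is compact and $\sigma$ is continuous. It also holds in case (c), with the discrete topology. The Appendix reduces cases (a) and (b) to (U).

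A uniformly continuous map $G\to M$ pushes the mean forward to a probability measure on $M$, so centers of mass are defined. We may differentiate under the mean, because all derivatives which occur are uniformly continuous.

\bigskip
\pf We first describe the argument. For a map $f:G\to M$ which is close to an approximate orbit $h\mapsto\sigma_hy$, put
\begin{equation}\label{eq-T}
(Tf)(h)=\mbox{the center of mass, over $k\in G$, of the points }\sigma_{hk^{-1}}(f(k)).
\end{equation}
The operator $T$ commutes with right translations. Its derivative is within $O(\delta)$ of a projection onto the tangent space to the approximate orbits.

A family of maps $\tau_h$ with $\tau_e=\id$ determines a submanifold of the space of maps $G\to M$, consisting of the maps $h\mapsto\tau_hy$. The operator $T$ carries this submanifold to the one determined by a new family $\tau'$. We show that $\tau\mapsto\tau'$ is a contraction. Its fixed point determines the only $T$-invariant submanifold of this kind, so that submanifold equals all of its right translates. This says exactly that the fixed point is an action.

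The end of the proof of each lemma below is marked by $\triangle$.

\step{1} We estimate the derivative of $T$. Let $K=(L+2)^2$. For $y\in M$, let $\calu_y$ be the set of uniformly continuous maps $f:G\to M$ with $d(f(h),\sigma_hy)\le K\epsilon$ for all $h$. Two elements of $\calu_y$ are joined within $\calu_y$ by moving each value along a geodesic.

For $f\in\calu_y$, the points in (\ref{eq-T}) lie within $(LK+1)\epsilon$ of $\sigma_hy$. Thus $Tf$ is defined and uniformly continuous, and $(Tf)(h)$ lies within the same distance of $\sigma_hy$. Substituting $kl$ for $k$ shows that
\begin{equation}\label{eq-equiv}
T\bigl(f(\,\cdot\,l)\bigr)(h)=(Tf)(hl)
\end{equation}
whenever both sides are defined.

For a bounded uniformly continuous vector field $v$ along $f$, put
$$\pi_yv=\int D\sigma_{k^{-1}}(\sigma_ky)\,v(k)\,dk\in T_yM .$$
Then $|\pi_yv|\le L|v|$.

\begin{lemma}\label{lem-DT}
For $f\in\calu_y$ and all $h$,
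$$DT_f(v)(h)=D\sigma_h(y)\,\pi_yv+O(\delta)|v|.$$
\end{lemma}
\pf By Lemma \ref{lem-geom}(3),
\begin{equation}\label{eq-kernel}
DT_f(v)(h)=\int W_k\,D\sigma_{hk^{-1}}(f(k))\,v(k)\,dk,
\end{equation}
with $W_k=I+O(\epsilon^2)$. Using (iii), then (ii), and then (iii) again, we have
\begin{align*}
D\sigma_{hk^{-1}}(f(k))&=D\sigma_{hk^{-1}}(\sigma_ky)+O(\delta)\\
&=D\sigma_h(\sigma_{k^{-1}}\sigma_ky)\,D\sigma_{k^{-1}}(\sigma_ky)+O(\delta)\\
&=D\sigma_h(y)\,D\sigma_{k^{-1}}(\sigma_ky)+O(\delta).
\end{align*}
The factor $D\sigma_h(y)$ can now be taken outside the mean. \lqed

Taking $h=e$ gives $DT_f(v)(e)=\pi_yv+O(\delta)|v|$. So the lemma may also be written as
\begin{equation}\label{eq-key}
DT_f(v)(h)=D\sigma_h(y)\,DT_f(v)(e)+O(\delta)|v| .
\end{equation}

\begin{lemma}\label{lem-near}
For $f\in\calu_y$ and all $h$, the distance from $(Tf)(h)$ to $\sigma_h((Tf)(e))$ is at most $(L+2)\epsilon$.
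\end{lemma}
\pf Join $f_0(h)=\sigma_hy$ to $f_1=f$ by geodesics, and compare the curves $a(t)=(Tf_t)(h)$ and $b(t)=\sigma_h((Tf_t)(e))$. By (ii), $(Tf_0)(h)$ is within $\epsilon$ of $\sigma_hy$, and $(Tf_0)(e)$ is within $\epsilon$ of $y$. Hence $d(a(0),b(0))\le(L+1)\epsilon$. By (\ref{eq-key}) and (iii), $|\dot a-\dot b|=O(\delta)K\epsilon$, which is less than $\epsilon$ for small $\delta$. \lqed

\step{2} We define the transform $\tau\mapsto\tau'$. Let $f\in\calu_y$, and let $v$ be a linear map from $T_yM$ to the vector fields along $f$. Call $v$ {\bf admissible} if $\|v(h)-D\sigma_h(y)\|\le1/(5L)$ for all $h$. Write $X_h=DT_f(v)(h)$, which is a linear map defined on $T_yM$.

\begin{lemma}\label{lem-slope}
If $v$ is admissible, then $\|X_e-I\|\le\frac12$, and $F_h(f,v)=X_hX_e^{-1}$ satisfies
$$F_h(f,v)=D\sigma_h(y)+O(\delta).$$
If $\tilde v$ is also admissible, then
$$\|F_h(f,v)-F_h(f,\tilde v)\|=O(\delta)\sup_k\|v(k)-\tilde v(k)\|.$$
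\end{lemma}
\pf By (ii), $D\sigma_{k^{-1}}(\sigma_ky)D\sigma_k(y)=I+O(\delta)$. Hence $\|\pi_yv-I\|\le\frac15+O(\delta)$, which gives the bound on $X_e$. The formula for $F_h$ then follows from (\ref{eq-key}). Finally,
$$X_hX_e^{-1}-\tilde X_h\tilde X_e^{-1}=\bigl[(X_h-\tilde X_h)-F_h(f,v)(X_e-\tilde X_e)\bigr]\tilde X_e^{-1}.$$
The bracket is estimated by applying (\ref{eq-key}) to $v-\tilde v$. \lqed

Let $\calt$ be the set of regular families $\tau$ with $\tau_e=\id$ and
$$d_0(\tau_h,\sigma_h)\le K\epsilon,\qquad d_1(\tau_h,\sigma_h)\le 1/(10L)\qquad\mbox{for all }h.$$
It contains $\sigma$. For $\tau\in\calt$ and $y\in M$, the map $f(k)=\tau_ky$ lies in $\calu_y$, and $v(k)=D\tau_k(y)$ is admissible. Put $A_h(y)=(Tf)(h)$, so that $DA_h(y)=X_h$.

By Lemmas \ref{lem-slope} and \ref{lem-osc}(3), $A_e$ is a diffeomorphism with $\|DA_e^{-1}\|\le2$. We define
$$\tau'_h=A_h\circ A_e^{-1}.$$
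Then $\tau'_e=\id$, and
\begin{equation}\label{eq-derivative}
\tau'_h(A_ey)=(Tf)(h),\qquad D\tau'_h(A_ey)=F_h(f,v).
\end{equation}
Since $d(A_ey,y)=O(\epsilon)$, Lemmas \ref{lem-near} and \ref{lem-slope} give
\begin{equation}\label{eq-improved}
d_0(\tau'_h,\sigma_h)\le(L+2)\epsilon,\qquad d_1(\tau'_h,\sigma_h)=O(\delta).
\end{equation}

We also need a qualitative fact. The center of mass is a Lipschitz function of the family of points. The map $\ell$ is smooth near the diagonal of the compact manifold $M\times M$, and $\sigma$ is regular. So the kernel in (\ref{eq-kernel}) is uniformly continuous in $(h,f)$, uniformly in $k$. Therefore:
\begin{itemize}
\item[($*$)] $(Tf)(h)$ and $F_h(f,v)$ are uniformly continuous in $(h,f)$, uniformly over admissible $v$.
\end{itemize}
Here $v$ is moved by parallel translation when $f$ moves. The modulus of continuity in ($*$) depends on $M$ and $\sigma$, and it will not enter our constants.

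By ($*$), (\ref{eq-derivative}), and Lemma \ref{lem-slope}, $\tau'$ is regular. With (\ref{eq-improved}), this shows that $\tau'\in\calt$.

\step{3} We show that the transform is a contraction for the distance $d_0(\tau,\tilde\tau)=\sup_hd_0(\tau_h,\tilde\tau_h)$.

\begin{lemma}\label{lem-contract}
For $\tau,\tilde\tau\in\calt$ we have $d_0(\tau',\tilde\tau')\le\frac12d_0(\tau,\tilde\tau)$.
\end{lemma}
\pf Fix $y$ and $h$. Join $f_0(k)=\tau_ky$ to $f_1(k)=\tilde\tau_ky$ by geodesics, which have speed at most $d_0(\tau,\tilde\tau)$. Put
$$z_t=(Tf_t)(e),\qquad a(t)=(Tf_t)(h),\qquad b(t)=\tau'_h(z_t).$$
Then $a(0)=b(0)$, while $a(1)=\tilde\tau'_h(z_1)$ and $b(1)=\tau'_h(z_1)$.

By (\ref{eq-key}), $\dot a=D\sigma_h(y)\dot z+O(\delta)d_0(\tau,\tilde\tau)$. By (\ref{eq-improved}) and (iii), the same formula holds for $\dot b$. Hence $d(a(1),b(1))=O(\delta)d_0(\tau,\tilde\tau)$. As $y$ varies, $z_1=\tilde A_ey$ runs over all of $M$. \lqed

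\step{4} Put $\tau^0=\sigma$ and $\tau^{n+1}=(\tau^n)'$. By Lemma \ref{lem-contract}, the $\tau^n$ converge uniformly to a family $\psi$. We must check that no differentiability is lost in the limit.

\begin{lemma}
The family $\psi$ belongs to $\calt$, and $\psi'=\psi$.
\end{lemma}
\pf For $\tau\in\calt$, let $\omega_\tau(\eta)=\sup_h\osc_\eta\tau_h$, which is at most $2L+2$. Take points $z=A_ey$ and $\tilde z=A_e\tilde y$ with $d(z,\tilde z)\le\eta\le\epsilon$. Then $d(y,\tilde y)\le2\eta$.

The corresponding maps $f$ and $\tilde f$ are within $O(\eta)$ of each other. After parallel translation, $\tilde v$ is admissible at $(y,f)$ and is within $\omega_\tau(2\eta)$ of $v$. By (\ref{eq-derivative}), Lemma \ref{lem-slope}, and ($*$),
$$\omega_{\tau'}(\eta)\le\textstyle\frac12\omega_\tau(2\eta)+\Omega(\eta),$$
where $\Omega$ does not depend on $\tau$ and tends to $0$ with $\eta$. For $n\ge j$ and $\eta\le2^{-j}\epsilon$, it follows that
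$$\omega_{\tau^n}(\eta)\le2^{-j}(2L+2)+\sum_{i<j}\Omega(2^i\eta).$$
Thus the derivatives $D\tau^n_h$ are equicontinuous in the point of $M$, uniformly in $n$ and $h$. By ($*$) and (\ref{eq-derivative}), the $\tau^n_h$ and their derivatives also have a common modulus of continuity in $h$.

The Arzel\`a--Ascoli theorem now shows that $\psi$ is regular and belongs to $\calt$. Lemma \ref{lem-contract} gives $\psi'=\psi$. \lqed

In particular, $\psi$ satisfies the estimates (\ref{eq-improved}), and it is the only fixed point in $\calt$.

\step{5} We show that $\psi$ is an action. Fix $l\in G$. By (\ref{eq-rules}), both $\sigma_{l^{-1}}\psi_l$ and $\psi_l\sigma_{l^{-1}}$ are $\approx\id$, so they are diffeomorphisms. Hence $\psi_l$ is a diffeomorphism with $\|D\psi_l^{-1}\|=O(1)$.

Consider the regular family $\theta_h=\psi_{hl}\psi_l^{-1}$, which has $\theta_e=\id$. By (\ref{eq-improved}) and (ii),
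$$d(\psi_{hl}y,\sigma_h\psi_ly)\le(L+2)\epsilon+\epsilon+L(L+2)\epsilon\le K\epsilon .$$
Also $\psi_{hl}\approx\sigma_h\psi_l$, so $d_1(\theta_h,\sigma_h)=O(\delta)$. Thus $\theta\in\calt$.

Let $A_h$ be the maps associated to $\psi$ in Step 2, so that $A_h=\psi_hA_e$. By (\ref{eq-equiv}), the maps associated to $\theta$ are $A_{hl}\psi_l^{-1}$. Therefore
$$\theta'_h=A_{hl}A_l^{-1}=\psi_{hl}\psi_l^{-1}=\theta_h .$$
Since the fixed point is unique, $\theta=\psi$. This means that $\psi_{hl}=\psi_h\psi_l$.

It remains to make the action smooth. Because $\psi$ is regular, the closure of $\psi(G)$ in the $C^1$ topology is a compact group of $C^1$ diffeomorphisms. Apply Remark \ref{rmk-palais} to the inclusion of this group. It gives homomorphisms to the $C^\infty$ diffeomorphisms which are as close to $\psi$ in the $C^1$ sense as we wish, uniformly over $G$. They are continuous on $G$, and they satisfy (\ref{eq-improved}) with slightly larger constants. This proves Theorem \ref{thm-main}. \qed

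\noindent{\bf Proof of Corollary \ref{cor-aac}.} The bound on second derivatives gives $\osc_r\sigma_g=O(r)$. It also makes the image of $\sigma$ relatively compact in the $C^1$ topology. Let $\delta$ be the larger of $\epsilon$ and $\sup_{g,h} d_1(\sigma_g\sigma_h,\sigma_{gh})$. Lemma \ref{lem-osc} with $r=\sqrt\epsilon$ shows that $\delta=O(\sqrt\epsilon)$.

We only need to normalize $\sigma_e$. Since $\sigma_e$ is onto, the inequality $d_0(\sigma_e\sigma_e,\sigma_e)\le\epsilon$ gives $d_0(\sigma_e,\id)\le\epsilon$. Lemma \ref{lem-osc}(2) then gives $d_1(\sigma_e,\id)\le\frac12$. Now we may cancel $D\sigma_e(x)$ from the relation
$$D\sigma_e(\sigma_ex)D\sigma_e(x)=D\sigma_e(x)+O(\delta),$$
and we find that $\sigma_e\approx\id$. Replace $\sigma_e$ by the identity, and apply Theorem \ref{thm-main}. \qed

\begin{rmk}{\em
The same proof applies when the bound on second derivatives is replaced by a common modulus of continuity for the $D\sigma_g$. The threshold $\epsilon_0$ then depends on $L$ and on that modulus, and smallness of the $C^0$ defect is still enough. We obtain $d_0(\psi_g,\sigma_g)=O(\epsilon)$, and $d_1(\psi_g,\sigma_g)$ tends to zero with $\epsilon$.}
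\end{rmk}

\section{Almost homomorphisms to groups of bisections}

In this section we prove Theorem \ref{thm-bis}. Implied constants may now depend on the embedded groupoid, on $Z$, and on $L$. They do not depend on $G$.

\bigskip
\pf We consider continuous maps $f:G\to\Gamma$ with constant source $y$ and with $f(e)=1_y$. The group acts on such maps by
$$f^l(h)=f(hl)f(l)^{-1}.$$
A homomorphism $\rho$ is the same thing as a choice of one such map $f_y(h)=\rho_h(y)$ for each $y$, in such a way that the set of chosen maps is invariant. We will write down an invariant equation which has exactly one solution near $h\mapsto\sigma_h(y)$ for each $y$. The implicit function theorem then makes the solution smooth in $y$.

\step{1} We may assume that $\sigma$ is continuous as a map to the $C^\infty$ sections, and that
\begin{equation}\label{eq-second}
\|D^2\sigma_g\|=O(\delta/\epsilon).
\end{equation}

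To arrange this, extend $\sigma_g$ to a tube about $M$ by nearest point projection, and convolve with a bump function of radius $\epsilon$. Add the difference between the unit section and its own convolution. Then project the value at $y$ to the nearest point of $s^{-1}(y)$. The result is a smooth section, equal to $1$ when $g=e$.

By (iii), the derivative of the extension varies by $O(\delta)$ on balls of radius $\epsilon$. So the new section satisfies (\ref{eq-second}), and it differs from $\sigma_g$ by $O(\epsilon)$ in $d_0$ and by $O(\delta)$ in $d_1$. By the chain rule and (iii), conditions (i)--(iii) persist, with $L$, $\epsilon$, and $\delta$ multiplied by bounded factors.

The products $\sigma_g\sigma_{g^{-1}}$ and $\sigma_{g^{-1}}\sigma_g$ are $C^1$ close to $1$. Hence each $\sigma_g$ is a bisection, and its inverse has bounded derivative. We write $\phi_g=t\circ\sigma_g$.

\step{2} We set up the equation. Let $A$ be the restriction of $\ker Ds$ to the units. Choose a diffeomorphism $\exp$ from a neighborhood of the zero section of $A$ to a neighborhood of the units, taking $A_y$ into $s^{-1}(y)$, with derivative the identity along the zero section. Call its inverse $\log$. Embed $A$ in a trivial bundle $M\times\reals^d$, and let $p(y)$ be the orthogonal projection onto $A_y$.

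Let $\lambda_g(y):A_y\to A_{\phi_gy}$ be the derivative at $\xi=0$ of
$$\xi\longmapsto(\sigma_g\cdot\exp\xi)\,\sigma_g(y)^{-1}.$$
This is the adjoint action of $\sigma_g$. It depends smoothly on the $1$-jet of the bisection, and it is multiplicative in the bisection. We regard $\lambda_g(y)$ and $\lambda_g(y)^{-1}$ as $d\times d$ matrices, extending them by zero on orthogonal complements. They are bounded, their derivatives in $y$ are $O(\delta/\epsilon)$, and by (ii),
\begin{equation}\label{eq-lambda}
\lambda_{hk^{-1}}(\phi_ky)=\lambda_h(y)\lambda_k(y)^{-1}+O(\delta).
\end{equation}

Let $E_y$ be the Banach space of continuous maps $b:G\to A_y$ with $b(e)=0$. We consider the maps
\begin{equation}\label{eq-chart}
f(h)=\sigma_h\cdot\exp b(h),\qquad b\in E_y,\quad|b|\le K\epsilon .
\end{equation}
The constant $K\ge1$ will be chosen in Step 5. Until then, implied constants do not depend on $K$, and we assume that $K\delta$ is small.

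To each such $f$ we attach an element $w_f$ of $E=C(G,\reals^d)$ and an operator $\Lambda_f$ on $E$:
\begin{align*}
w_f(h)&=\int\log\Bigl(\bigl(\sigma_{hk^{-1}}\cdot f(k)\bigr)f(h)^{-1}\Bigr)\,dk\ \in A_{tf(h)},\\
(\Lambda_fv)(h)&=p(tf(h))\int\lambda_{hk^{-1}}(tf(k))\,v(k)\,dk .
\end{align*}
Both are smooth functions of $(y,b)$ in local trivializations of $A$. Indeed, the integrands are smooth functions of $(y,b(h),b(k))$, and all their derivatives are continuous in $(h,k)$.

By (\ref{eq-second}) and (\ref{eq-lambda}), the first derivatives of $\Lambda_f$ are $O(\delta/\epsilon)$, and $\Lambda_f=\Pi_y+O(K\delta)$, where
$$(\Pi_yv)(h)=\lambda_h(y)\int\lambda_k(y)^{-1}v(k)\,dk .$$
The operator $\Pi_y$ is a projection of bounded norm. We may therefore form the spectral projection
$$Q_f=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-\Lambda_f)^{-1}dz=\Pi_y+O(K\delta).$$
It is smooth in $(y,b)$, with first derivatives $O(\delta/\epsilon)$. Its range lies in that of $\Lambda_f$. Put
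$$n_f=(I-Q_f)\,w_f ,$$
so that $n_f(h)\in A_{tf(h)}$. Our equation is $n_f=0$.

Substituting $kl$ for $k$ shows that $w_{f^l}$ is the right translate of $w_f$ by $l$, and that this translation conjugates $\Lambda_f$ to $\Lambda_{f^l}$. So whenever $f$ and $f^l$ are both of the form (\ref{eq-chart}),
\begin{equation}\label{eq-ninv}
n_{f^l}(h)=n_f(hl).
\end{equation}

\step{3} We differentiate the equation. For $\dot b\in C(G,A_y)$, write $(J\dot b)(h)=\lambda_h(y)\dot b(h)$. Note that $\Pi_yJ\dot b=J\int\dot b$, where $\int\dot b$ is regarded as a constant function.

\begin{lemma}\label{lem-n}
We have $|n_f|=O(\epsilon+|b|)$, $\partial_yn_f=O(K\delta)$, and
$$\partial_bn_f\,\dot b=J\bigl(\textstyle\int\dot b-\dot b\bigr)+O(K\delta)|\dot b|.$$
\end{lemma}
\pf With $\xi=b(h)$ and $\xi'=b(k)$, the integrand of $w_f(h)$ is
$$\log\Bigl(\bigl((\sigma_{hk^{-1}}\sigma_k)\cdot\exp\xi'\bigr)(\sigma_h\cdot\exp\xi)^{-1}\Bigr).$$
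Replace $\sigma_{hk^{-1}}\sigma_k$ by $\sigma_h$. By (ii), this changes the integrand by $O(\epsilon)$, and it changes its differential in $(y,\xi,\xi')$ by $O(\delta)$.

The new integrand vanishes when $\xi=\xi'$. Its differential at $\xi=\xi'=0$ is therefore $\lambda_h(y)(\dot\xi'-\dot\xi)$, with no term in $\dot y$. By (\ref{eq-second}), this differential changes by $O(K\delta)$ as $\xi$ and $\xi'$ range over the ball of radius $K\epsilon$. So the three estimates hold for $w_f$.

They pass to $n_f$ for two reasons. The derivatives of $Q_f$, applied to $w_f$, are $O(\delta/\epsilon)\,O(K\epsilon)=O(K\delta)$. Also, $\Pi_y$ annihilates $J(\int\dot b-\dot b)$. \lqed

\step{4} We solve the equation. Define $\Theta(y,b)\in E_y$ by
$$\Theta(y,b)(h)=p(y)\,n_f(e)-\lambda_h(y)^{-1}n_f(h).$$

\begin{lemma}\label{lem-same}
$\Theta(y,b)=0$ if and only if $n_f=0$.
\end{lemma}
\pf Suppose that $\Theta(y,b)=0$, and put $m(h)=p(\phi_hy)n_f(h)$. Then $m(h)=\lambda_h(y)p(y)n_f(e)$, so $\Pi_ym=m$. Since $n_f(h)\in A_{tf(h)}$, we have $|n_f-m|=O(K\epsilon)|n_f|$. Using $Q_fn_f=0$, we obtain
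$$n_f=(n_f-m)+\Pi_y(m-n_f)+(\Pi_y-Q_f)n_f=O(K\delta)|n_f| .$$
Hence $n_f=0$. The converse is clear. \lqed

By Lemma \ref{lem-n} and the condition $\dot b(e)=0$,
$$|\Theta(y,0)|\le\textstyle\frac12C_1\epsilon,\qquad\partial_b\Theta=I+O(K\delta),\qquad\partial_y\Theta=O(K\delta),$$
where $C_1$ does not depend on $K$. Suppose that $K>C_1$. Then $b\mapsto b-\Theta(y,b)$ maps the ball $|b|\le K\epsilon$ to itself and contracts it by a factor $\frac12$.

So $\Theta(y,\cdot)$ has a unique zero $b_y$ in this ball, and $|b_y|\le C_1\epsilon$. By the implicit function theorem, $b_y$ is a smooth function of $y$, with derivative $O(K\delta)$. Let $f_y$ be the corresponding map (\ref{eq-chart}).

\step{5} We prove invariance. Fix $y$ and $l$, and put $z=tf_y(l)$. The map $f_y^l$ has source $z$ and takes the value $1_z$ at $e$. By (i), (ii), and the bound on $b_y$, the arrow $f_y^l(h)$ lies within $O(\epsilon)$ of $\sigma_h(z)$. So $f_y^l$ has the form (\ref{eq-chart}) at the point $z$, with
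$$b(h)=\log\bigl(\sigma_h^{-1}\cdot f_y^l(h)\bigr),\qquad|b|\le C_2\epsilon,$$
where $C_2$ does not depend on $K$.

Now fix $K>\max(C_1,C_2,1)$, and then take $\delta_0$ small. By (\ref{eq-ninv}) and Lemma \ref{lem-same}, $f_y^l$ solves the equation at $z$. Uniqueness gives $f_y^l=f_z$, that is,
$$f_y(hl)=f_z(h)f_y(l).$$
The smooth sections $\rho_h(y)=f_y(h)$ therefore satisfy $\rho_{hl}=\rho_h\rho_l$ and $\rho_e=1$. In particular, they are bisections. Since $y\mapsto b_y$ is smooth as a map into $C(G,\reals^d)$, the map $\rho$ is continuous in the $C^\infty$ topology. The bounds on $b_y$ and its derivative, together with (iii), give the required estimates. \qed

\section{Final remarks}

\subsection{Are the hypotheses needed?}

In each of the following examples, $G$ has two elements. An almost action is then a single map $\phi$ whose square is near the identity. The first two examples use conjugation by rapidly oscillating maps, in the manner of Anosov and Katok \cite{ak}.

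\medskip\noindent{\bf The oscillation condition.} Let $m$ be even, and let $0<a\le\frac12$. On $\reals/2\pi\integers$, let $\chi(x)=x+\frac am\sin mx$, and let $R$ be rotation by $\pi+\pi/m$. Put $\phi=\chi R\chi^{-1}$. Then $\phi^2$ is rotation by $2\pi/m$, and
$$\phi'(\chi(x))=\frac{1-a\cos mx}{1+a\cos mx}.$$
We claim that every $C^1$ involution $\psi$ has $\sup|\psi'-\phi'|\ge a/10$.

Suppose not, and let $\mu=\max\log\phi'$, which is at least $2a$. Then $u=\log\psi'$ is defined and lies within $\mu/4$ of $\log\phi'$. Call a passage of $u$ from a value $\ge\mu/2$ to a value $\le-\mu/2$, or the reverse, a swing. Going once around the circle, $u$ makes exactly $2m$ swings.

On the other hand, $u\circ\psi=-u$. If $u(x)\ge\mu/2$, the arc from $x$ to $\psi x$ contains an odd number of swings. Its image under $\psi$, which is the complementary arc, contains the same number. So $m$ is odd, a contradiction.

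Thus (iii) cannot be dropped, even when $L$ is close to $1$ and the defect is small in the $C^\infty$ sense. Since the oscillation here is $O(a)$, the order of the bound $C\delta$ in Theorem \ref{thm-main} is sharp.

\medskip\noindent{\bf The bound on first derivatives.} On $(\reals/2\pi\integers)^2$, let
$$\phi(x,y)=(x+\pi/m,\ y+\sin mx),\qquad m\ge2 .$$
Then $\phi^2$ is translation by $(2\pi/m,0)$. Suppose that a continuous involution lay within $\frac12$ of $\phi$. It would have a lift to $\reals^2$ moving every point by less than $\pi$. The square of this lift is a deck translation of length less than $2\pi$, so the lift is an involution.

The lift descends to $(\reals/2\pi N\integers)^2$ for every $N$, and after rescaling its orbits there are arbitrarily small. By Newman's theorem \cite{ne}, a periodic homeomorphism of a compact connected manifold with sufficiently small orbits is the identity. But $\phi$ moves some points by at least $1$. So without any bound on derivatives, even $C^0$ stability fails.

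\medskip\noindent{\bf The injectivity radius.} Let $M$ be the quotient of $\reals\times(\reals/\integers)^2$ by the map $\gamma(x,y,z)=(x+2\pi,y,z+y)$. Give $M$ the metric with orthonormal coframe
$$dx,\qquad\eta\,dy,\qquad\eta^2\bigl(dz-\textstyle\frac{x}{2\pi}\,dy\bigr).$$
Its connection coefficients are constants of size $O(\eta)$, so its curvature tends to zero with $\eta$.

The derivative of $\phi(x,y,z)=(x+\pi,y,z)$ has a constant matrix $I+O(\eta)$ in this frame. The square $\phi^2$ preserves the tori on which $x$ is constant, and these have diameter $O(\eta)$. So $\phi$ has bounded first and second derivatives, and $\phi^2$ is within $O(\eta)$ of the identity in the $C^1$ sense.

A continuous involution at distance less than $1$ from $\phi$ would lift to a map of $\reals\times(\reals/\integers)^2$ which increases $x$ by amounts between $\pi-1$ and $\pi+1$. The square of the lift would be $\gamma$. But $\gamma$ acts on first homology by an elementary matrix, which has no square root in $GL_2(\integers)$.

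\subsection{Possible extensions}

The examples above use a disconnected group. When $G$ is connected and $\sigma$ is continuous, the defects form a connected set, and they cannot imitate a lattice as they do in the first two examples. We do not know whether (iii) can then be dropped, if the constants are allowed to depend on the dimension.

For compact groups which are neither Lie groups nor amenable as discrete groups, we have assumed that $\sigma$ is measurable. We do not know whether this is necessary. It would also be useful to express the constants in Theorem \ref{thm-bis} in terms of a notion of bounded geometry for groupoids, as Theorem \ref{thm-main} does for the pair groupoid.

\appendix
\section{Appendix: Removing continuity}

We reduce cases (a) and (b) of Theorem \ref{thm-main} to hypothesis (U). In case (a), let $S=G$. In case (b), let $S$ be the commutator subgroup of the identity component of $G$, which is compact, connected, semisimple, and normal.

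In case (b), the following lemma adapts van der Waerden's proof \cite{vdw} of automatic continuity. For linear almost representations, see Shtern \cite{sh}.

\begin{lemma}\label{lem-cont}
There is a neighborhood $V$ of $e$ in $S$ such that $\sigma_g\approx\id$ for all $g\in V$, with constants depending only on $L$.
\end{lemma}
\pf By (\ref{eq-rules}), the relation $\sigma_g\approx\sigma_{g'}$ implies $\sigma_{g^{-1}g'}\approx\id$. The property $\sigma_g\approx\id$ passes to inverses, to conjugates, and to products of a bounded number of elements.

In case (a), cover $\sigma(G)$ by finitely many open sets of $d_0$-diameter at most $\epsilon$ and $d_1$-diameter at most $\delta$. The preimage $B$ of one of them has positive Haar measure. By the Steinhaus--Weil theorem, $B^{-1}B$ is a neighborhood of $e$.

In case (b), we may assume that $S$ is nontrivial. Let $u_0$ generate a dense subgroup of a maximal torus of $S$, with Lie algebra $\mathfrak t$. By relative compactness, $\sigma_{u_0^i}\approx\sigma_{u_0^j}$ for some $i\ne j$. Then $u=u_0^{j-i}$ has $\sigma_u\approx\id$. It also generates a dense subgroup of the torus, so the image of $\Ad_u-I$ is $\mathfrak t^\perp$.

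Choose $a\in S$ with $\mathfrak t\cap\Ad_a\mathfrak t=0$. To see that this is possible, suppose that $\xi\neq0$ and $\Ad_a\xi$ both lie in $\mathfrak t$. They are then conjugate under the Weyl group, so $a$ lies in one of finitely many cosets of the centralizer of $\xi$. Only finitely many such centralizers occur, and all have positive codimension because $S$ is semisimple.

The map
$$(b,c)\longmapsto(ubu^{-1}b^{-1})\,a\,(ucu^{-1}c^{-1})\,a^{-1}$$
is a submersion at $(e,e)$, since $\mathfrak t^\perp+\Ad_a\mathfrak t^\perp$ is the whole Lie algebra. Its image contains a neighborhood of $e$, and it consists of products of four conjugates of $u^{\pm1}$. \qed

Cover $S$ by finitely many sets $g_iV$, with $g_1=e$. Take a subordinate continuous partition of unity $\chi_i$ with $\chi_1(e)=1$. For $c\in S$, let $\sigma'_c(x)$ be the center of mass of the points $\sigma_{g_i}(x)$ with weights $\chi_i(c)$. If $\chi_i(c)\ne0$, then $\sigma_{g_i}\approx\sigma_c$. By Lemma \ref{lem-geom}(3), $\sigma'_c\approx\sigma_c$, and $\sigma'_c$ depends continuously on $c$ in the $C^1$ topology. This settles case (a).

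In case (b), choose representatives $r$ for the cosets of $S$, including $e$, and put $\sigma'_{rc}=\sigma_r\sigma'_c$ for $c\in S$. Then $\sigma'_g\approx\sigma_g$ for all $g$, so $\sigma'$ is an $(L+1,O(\epsilon),O(\delta))$-almost action.

Give $G$ the topology in which $S$, with its own topology, is an open subgroup. Since $G$ is compact in its original topology, the new one has a basis of conjugation-invariant neighborhoods of $e$. The family $\sigma'$ is regular for it, because the $D\sigma_r$ are equicontinuous. Finally, $G/S$ is virtually abelian, so it has an invariant mean. Integrating over each coset of $S$ and then applying this mean gives a right-invariant mean on the bounded uniformly continuous functions on $G$. Thus $\sigma'$ satisfies (U).

\end{document}
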